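\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\mR{{\mathbb R}}\def\mX{{\mathbb X}}\def\mD{{\mathbb D}}
\def\cL{{\mathcal L}}\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cR{{\mathcal R}}
\def\sE{{\mathscr E}}\def\fg{{\mathfrak g}}\def\fh{{\mathfrak h}}
\def\sfb{{\mathsf b}}\def\sfz{{\mathsf z}}
\def\dif{{\rm d}}\def\dis{{\bf d}}\def\e{{\rm e}}\def\p{\partial}\def\eps{\varepsilon}
\def\Ad{{\rm Ad}}\def\Op{{\rm Op}}\def\rS{{\rm S}}\def\supp{{\rm supp}\,}
\allowdisplaybreaks

\begin{document}

\title{A nonlocal Rothschild--Stein theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
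Let $\cL=\cA+b\cdot\nabla$, where $\cA$ is a symmetric $\alpha$-stable operator with jumps $x\mapsto x+\sigma(x,z)$. The spectral measure is arbitrary, and the intensity is H\"older continuous in $x$ and measurable in $z$. Give weight $\alpha$ to $b$ and weight $m$ to the $m$-th Taylor coefficient of the jumps. If the Lie brackets of weight at most $s$ span $\mR^d$ uniformly, we prove the maximal estimate
$$
\|b\cdot\nabla u\|_p+\|\cA u\|_p+\|\Delta^{\frac{\alpha}{2s}}u\|_p\le C\big(\|\cL u\|_p+\|u\|_p\big)
$$
for all $\alpha\in(0,2)$ and $p\in(1,\infty)$, together with parabolic, local and Schauder versions. Estimates of this kind were known for kinetic and Kolmogorov type operators. The main step shows that the resolvent of a stable-like process on a nilpotent group has, away from its pole, an $L^1$-regularity strictly better than the order $\alpha$ of the generator.
\end{abstract}

\maketitle

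\section{Introduction}

\subsection{Background}
Let $A_0,\dots,A_n$ be smooth vector fields and $\cL^{(2)}=\sum_{k\ge1}A_k^2+A_0$. H\"ormander \cite{Ho} showed that $\cL^{(2)}$ is hypoelliptic under the bracket condition. The quantitative form of this theorem is due to Folland \cite{Fo} on homogeneous groups and to Rothschild and Stein \cite{RS} in general. Give weight $2$ to $A_0$ and weight $1$ to the other fields, and suppose that the brackets of weight at most $s$ span. Then, for $1<p<\infty$ and $u$ supported in a fixed compact set,
\begin{align}\label{RS}
\|A_0u\|_p+\sum_{k,l\ge1}\|A_kA_lu\|_p+\|\Delta^{\frac1s}u\|_p\le C\big(\|\cL^{(2)}u\|_p+\|u\|_p\big).
\end{align}
Thus transport and diffusion cannot cancel each other. This estimate and its H\"older analogue identify the domain of $\cL^{(2)}$, and they are the basis of the perturbation theory and the nonlinear theory of such operators.

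The nonlocal counterpart of $\cL^{(2)}$ is the generator of an SDE driven by an $\alpha$-stable process,
\begin{align}\label{OP}
\cL^{(\alpha)}_{\sigma,b}u(x):={\rm p.v.}\int_{\mR^n}\frac{u(x+\sigma(x)z)-u(x)}{|z|^{n+\alpha}}\dif z+b(x)\cdot\nabla u(x),\qquad\alpha\in(0,2).
\end{align}
Zhang \cite{Zh1} proved that it has a heat kernel when the columns of $\sigma$ and their iterated brackets with $b$ span. He also proved smoothness of the kernel for constant $\sigma$ under a uniform condition. Non-constant $\sigma$ was treated in \cite{Zh2}, and brackets among the noise fields by Hao, Peng and Zhang \cite{HPZ}. These works use the Malliavin calculus. Their short time bounds lose large powers of $t$ and do not give an estimate like \eqref{RS}.

Maximal estimates are known for special geometries. For the fractional kinetic operator $\p_t+{\rm v}\cdot\nabla_x-\Delta^{\alpha/2}_{\rm v}$, the $L^2$ theory is in \cite{Bo,MX,Al} and the $L^p$ estimate is due to Chen and Zhang \cite{CZ}; see also \cite{AN}. Huang, Menozzi and Priola \cite{HMP} treated constant $\sigma$ with a dilation invariant linear drift. They point out that a general drift matrix already lies outside their framework. Schauder estimates for kinetic operators and Kolmogorov chains are in \cite{HWZ,IS,Ma}. In all these works the noise is nondegenerate in a fixed group of variables, and the drift carries it to the other variables along a chain.

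It is therefore natural to ask whether H\"ormander's condition alone implies the analogue of \eqref{RS} for nonlocal operators. We show that it does.

\subsection{Main results}
Let $\Sigma$ be a finite symmetric measure on $\mathbb S^{n-1}$ and put
$$
\nu_0(\dif z):=t^{-1-\alpha}\dif t\,\Sigma(\dif\omega),\qquad z=t\omega .
$$
No regularity of $\Sigma$ is required; it may be a finite sum of point masses. Write $\phi_z(x):=x+\sigma(x,z)$ and, for bounded measurable $a(x,z)$,
$$
\cA_au(x):=\frac12\int_{|z|\le\delta}\big(u(\phi_z(x))+u(\phi_{-z}(x))-2u(x)\big)a(x,z)\nu_0(\dif z).
$$
We study $\cL:=\cA_\kappa+b\cdot\nabla$ under the following assumptions.
\begin{enumerate}
\item[{\bf(H1)}] $b$ and $\sigma$ are $C_b^\infty$ on $\mR^d$ and on $\mR^d\times\{|z|\le1\}$ respectively, and $\sigma(x,0)=0$. The number $\delta\in(0,1)$ is so small that $|\nabla_x\sigma(x,z)|\le\frac12$ for $|z|\le\delta$.
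\item[{\bf(H2)}] $\kappa:\mR^d\times\mR^n\to[\kappa_0^{-1},\kappa_0]$ is measurable and even in $z$, and $|\kappa(x,z)-\kappa(y,z)|\le\kappa_0|x-y|^\beta$ for some $\beta\in(0,1)$.
\end{enumerate}
To state H\"ormander's condition, expand in $z$:
$$
(z\cdot\nabla_z\phi_z)\circ\phi_z^{-1}\sim\sum_{m\ge1}Z_m(z).
$$
Here $Z_m(z)$ is a vector field on $\mR^d$ which is a homogeneous polynomial of degree $m$ in $z$. Let $\sE_m$ be the linear span of $\{Z_m(\omega):\omega\in\supp\Sigma\}$, and fix a basis of it. Give these basis fields the weight $m$, and give $b$ the weight $\alpha$. By a {\it bracket} we mean one of these fields or an iterated Lie bracket of them. Its weight is the sum of the weights of its entries.
\begin{enumerate}
\item[{\bf(UH)}] For some $s>0$, the brackets $X_1,\dots,X_q$ whose weights $w_1,\dots,w_q$ are at most $s$ satisfy
$$
\inf_{x\in\mR^d}\inf_{|v|=1}\sum_{j=1}^q|v\cdot X_j(x)|^2>0 .
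$$
\end{enumerate}
For a vector field $X$ with flow $\e^{tX}$ and $\vartheta\in(0,2)$, set
$$
|X|^\vartheta u:=\int_0^1\big(2u-u\circ\e^{tX}-u\circ\e^{-tX}\big)t^{-1-\vartheta}\dif t .
$$
Let $\mD_p$ be the completion of $W^{2,p}(\mR^d)$ in the norm $\|u\|_p+\|b\cdot\nabla u\|_p+\|\cA_1u\|_p$. Our first result is the nonlocal form of \eqref{RS}.

\begin{theorem}\label{Th1}
Assume {\bf(H1)}, {\bf(H2)} and {\bf(UH)}, and let $1<p<\infty$. There is a constant $C$ such that, for all $u\in W^{2,p}(\mR^d)$ and all $a$ with $\sup_z\|a(\cdot,z)\|_{C^\beta}\le1$,
\begin{align}\label{Max}
\|b\cdot\nabla u\|_p+\|\cA_au\|_p+\sum_{j=1}^q\big\||X_j|^{\frac\alpha{w_j}}u\big\|_p+\|\Delta^{\frac{\alpha}{2s}}u\|_p\le C\big(\|\cL u\|_p+\|u\|_p\big).
\end{align}
Moreover, for some $\lambda>0$, the operator $\lambda-\cL$ extends to an isomorphism of $\mD_p$ onto $L^p(\mR^d)$. In particular, the $L^p$-domain of $\cL$ does not depend on $\kappa$.
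\end{theorem}

\begin{remark}\rm
If $\sigma(x,z)=\sigma(x)z$, then $Z_1(z)=\sigma z$ and $Z_2(z)=-(\sigma z\cdot\nabla)\sigma z$. The conditions in \cite{Zh1,Zh2,HPZ} use only $Z_1$ and $b$. The uniform condition of \cite{Zh1}, with at most $j_0-1$ brackets with $b$, gives {\bf(UH)} with $s=1+(j_0-1)\alpha$. For Kolmogorov chains, the exponents $\alpha/w_j$ are those of \cite{CZ,HMP}, where they are dictated by scaling. The higher $Z_m$ can matter: for $\sigma(x,z)=(z,z^2)$ and $b=0$ on $\mR^2$, we have $Z_1(1)=\p_1$, $Z_2(1)=2\p_2$ and $s=2$.
\end{remark}

For H\"older estimates we use the quasi-distance
$$
\dis(x,y):=\min_{c\in[-1,1]^q}\Big(\max_j|c_j|^{1/w_j}+\big|\e^{\sum c_jX_j}(x)-y\big|^{1/s}\Big).
$$
Let $C^\gamma_\dis$ be the space with norm $\|f\|_{(\gamma)}:=\|f\|_\infty+\sup_{x\ne y}|f(x)-f(y)|/\dis(x,y)^\gamma$.

\begin{theorem}\label{Th2}
Assume {\bf(H1)}, {\bf(H2)} and {\bf(UH)}. There is $\gamma_0>0$ such that, for each $\gamma\in(0,\gamma_0)$, all $u\in C^3_b(\mR^d)$ and all $a$ as above,
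\begin{align*}
\|b\cdot\nabla u\|_{(\gamma)}+\|\cA_au\|_{(\gamma)}&+\sum_{j=1}^q\big\||X_j|^{\frac\alpha{w_j}}u\big\|_{(\gamma)}+\|\Delta^{\frac{\alpha}{2s}}u\|_{(\gamma)}\\
&\le C\big(\|\cL u\|_{(\gamma)}+\|u\|_\infty\big).
\end{align*}
If $\sigma(x,z)=\sigma(x)z$, this remains true when the integrals defining $\cA_a$ and $\cL$ are taken over all $z\in\mR^n$. In particular, it holds for the operator \eqref{OP}.
\end{theorem}

There are parabolic and local versions. The local one needs only the pointwise bracket condition, and no growth condition.

\begin{corollary}\label{Co1}
Assume {\bf(H1)} and {\bf(H2)}, and suppose that {\bf(UH)} holds for some $s\ge\alpha$ with the field $b$ itself removed from the list. Then, for $1<p<\infty$ and $u\in W^{2,p}(\mR\times\mR^d)$,
$$
\|\p_tu-b\cdot\nabla u\|_p+\|\cA_\kappa u\|_p+\|\Delta_x^{\frac{\alpha}{2s}}u\|_p\le C\big(\|\p_tu-\cL u\|_p+\|u\|_p\big).
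$$
\end{corollary}

\begin{corollary}\label{Co2}
Let $b$ and $\sigma$ in \eqref{OP} be smooth, and let $U\Subset U'$ be bounded open sets. Suppose that, for some $s\ge1$, the brackets of weight at most $s$ span $\mR^d$ at each point of $\overline{U'}$. Then, for $1<p<\infty$ and $u\in C_c^\infty(U)$,
$$
\|b\cdot\nabla u\|_p+\|\Delta^{\frac{\alpha}{2s}}u\|_p\le C\big(\|\cL^{(\alpha)}_{\sigma,b}u\|_{L^p(U')}+\|u\|_\infty\big).
$$
One may replace $\|u\|_\infty$ by $\|u\|_p$ if $p>sd/\alpha$, and for every $p$ if $\sigma$ is constant.
\end{corollary}

\begin{remark}\rm
Corollary \ref{Co2} applies to every operator in \cite[Theorem 1.1]{Zh1}. The jumps are truncated in Theorem \ref{Th1} because $\phi_z$ need not be invertible for large $z$, so that large jumps need not act on $L^p$; see \cite{Zh2}. We do not determine the best $\gamma_0$. We also do not treat non-symmetric noise, H\"older drifts as in \cite{HWZ,Ma}, or coefficients measurable in time as in \cite{CZ}.
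\end{remark}

\subsection{Arguments and related results}
As in \cite{RS}, we invert a model operator on a free nilpotent group and transfer the inverse to $\mR^d$. In the local theory the fundamental solution of the model is smooth away from its pole. Here the L\'evy measure lives on a thin subset of the group, so this smoothness is not available, and there is no explicit formula to replace it. The obstruction is that conjugation by one large jump turns a small displacement into a much larger one.

Singular integral theory needs the kernel to have an $L^1$-regularity strictly above $\alpha$. This is Proposition \ref{Key}, the main new step. We prove it by descending induction along a central series. At each stage, the part of a derivative created by large jumps lies deeper in the series, where regularity is already known. The transfer to $\mR^d$ needs no lifting of the vector fields, since we take the model of much higher step than $s$.

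Several ingredients come from earlier work. Extracting smooth components from a convolution power is a form of Nummelin's splitting, used for regularization by Bally and Rey \cite{BR}. The rank argument in Lemma \ref{Doe} is the accessibility argument of control theory \cite{SJ}. Lemma \ref{Geo} is a version of the doubling theorem of Nagel, Stein and Wainger \cite{NSW}. Our use of almost orthogonality is in the spirit of \cite{CNSW}.

On homogeneous groups, G\l owacki studied Rockland type $L^2$ estimates for non-differential convolution operators \cite{G1} and the regularity of symmetric stable densities \cite{G2}. Proposition \ref{Key} is related to the latter work, but we need to allow a drift and a L\'evy measure which is not homogeneous. For maximal hypoellipticity of differential operators see \cite{AMY}. For nondegenerate nonlocal operators with rough kernels see \cite{Ry}.

\subsection{Layout and notations}
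Section 2 introduces the group, the geometry and a singular integral lemma. Section 3 proves the regularity of the model resolvent. Section 4 builds a parametrix when $\kappa$ does not depend on $x$. The main results are proved in Section 5. We use the following conventions.
\begin{itemize}
\item $w_0:=1\wedge\alpha$. Every weight is at least $w_0$, and $\alpha<2w_0$.
\item $\|m\|$ is the total variation of a measure $m$, and $\delta_g$ is the Dirac mass at $g$. Integrable functions are identified with measures.
\item $\|T\|_\rS:=\|T\|_{L^1\to L^1}+\|T\|_{L^\infty\to L^\infty}$. It dominates every $L^p$ operator norm.
\item $C^\eps$ is the usual space of bounded H\"older functions.
\item Constants $C,c$ depend on $\kappa$ only through $\kappa_0$ and $\beta$. They do not depend on the scale parameters $r,\rho,j,k,l$.
\end{itemize}

\section{Preliminaries}

\subsection{A nilpotent model}
Fix an integer
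\begin{align}\label{N}
N\ge6s+4+\tfrac{8\alpha}{2-\alpha}.
\end{align}
Take the free Lie algebra generated by a symbol $\sfb$ of weight $\alpha$ and by abstract copies of $\sE_1,\dots,\sE_N$. Let $\fg$ be its quotient by all brackets of weight greater than $N$. Choose a basis $Y_1,\dots,Y_D$ of $\fg$ which consists of brackets and contains $\sfb$, with weights $w_1\le\dots\le w_D$. Let $X_i$ be the corresponding bracket of vector fields.

Every bracket of weight $w\le N$ is a linear combination of the $X_i$ with $w_i=w$. So from now on we may take the list in {\bf(UH)} to be $X_1,\dots,X_q$, where $q$ is the last index with $w_q\le s$. This changes $\dis$ only up to constant factors. By {\bf(UH)}, every $C_b^\infty$ vector field is a combination of $X_1,\dots,X_q$ with $C_b^\infty$ coefficients.

Let $G$ be $\fg$ with the Baker--Campbell--Hausdorff (BCH) product and identity $e$. Lebesgue measure is a Haar measure on $G$. For $g=\sum g_iY_i$ put
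$$
\Theta_rg:=\sum r^{w_i}g_iY_i,\qquad|g|:=\max_i|g_i|^{1/w_i}.
$$
Then $|gh|\le C(|g|+|h|)$. For $Y\in\fg$, let $Y*m$ and $m*Y$ be the derivatives at $t=0$ of $\delta_{\exp tY}*m$ and $m*\delta_{\exp tY}$. On functions, $Y*F=-\tilde YF$, where $\tilde Y$ is the right invariant field. For a possibly empty word $I=(i_1,\dots,i_\ell)$ we write $|I|=\ell$, $w(I)=\sum w_{i_k}$, $Y^I=Y_{i_1}*\dots*Y_{i_\ell}$ and $X^I=X_{i_1}\cdots X_{i_\ell}$. We call $I$ {\it low} if all its letters are at most $q$.

Write $\Ad_{g^{-1}}Y_i=\sum_{i'}p_{ii'}(g)Y_{i'}$. Then $p_{ii}=1$. Every other nonzero $p_{ii'}$ has $w_{i'}>w_i$ and is a polynomial, homogeneous of degree $w_{i'}-w_i$ for the dilations $\Theta_r$. For a measure $m$ and a function $F$,
\begin{align}\label{Ad}
Y_i*m=\sum_{i'}(p_{ii'}m)*Y_{i'},\qquad(F*Y_i)(g)=\sum_{i'}p_{ii'}(g^{-1})(Y_{i'}*F)(g).
\end{align}

Put $\Phi_g:=\e^{\sum g_iX_i}$. We say that a function $c(x,g)$ has {\it order} $m$ if it is $C_b^\infty$ for $g$ in bounded sets and its Taylor expansion at $g=0$ contains only monomials of weighted degree at least $m$. Then $|c|\le C|g|^m$ for $|g|\le1$, and $\tilde Y_ic$ has order $m-w_i$. The same language is used for functions of $(x,g,h)$.

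The Taylor series of $f(\Phi_h(\Phi_g(x)))$ in $(g,h)$ is the formal series $\e^{\sum g_iX_i}\e^{\sum h_iX_i}f(x)$. Hence the BCH formula shows that
\begin{align}\label{BCH}
\Phi_h(\Phi_g(x))-\Phi_{gh}(x)\quad\text{has order }N.
\end{align}
Differentiating in one variable at the origin, we see that
\begin{align}\label{BCH1}
\nabla\Phi_g(x)X_i(x)-\tilde Y_i\Phi_g(x)\quad\text{and}\quad X_i(\Phi_g(x))-\tfrac{\dif}{\dif t}\Phi_{g\exp tY_i}(x)\big|_{t=0}
\end{align}
have order $N-w_i$.

For $\omega\in\supp\Sigma$, let $\sfz_m(\omega)\in\fg$ be the copy of $Z_m(\omega)$, and put $\xi(t,\omega):=\sum_{m\le N}t^{m-1}\sfz_m(\omega)$. Define the model jump $J(t\omega)\in G$ by $\p_tJ=J\xi$ and $J(0)=e$. This is consistent for negative $t$, because $\xi(-t,-\omega)=-\xi(t,\omega)$. It mimics the expansion
\begin{align}\label{Z}
Z(t,\omega):=(\p_t\phi_{t\omega})\circ\phi_{t\omega}^{-1}=\sum_{m\le N}t^{m-1}Z_m(\omega)+O(t^N)\quad\text{in }C_b^\infty .
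\end{align}
Scaling, together with \eqref{BCH1}, \eqref{Z} and Gronwall's inequality, gives
\begin{align}\label{J}
J(rz)=\Theta_rJ(z),\qquad|J(z)|\le C|z|,\qquad|\phi_z(x)-\Phi_{J(z)}(x)|\le C|z|^N,
\end{align}
the last bound holding for $|z|\le\delta$.

\subsection{Geometry and test operators}

\begin{lemma}\label{Geo}
We have $\dis(x,y)\asymp\dis(y,x)\asymp\min_{|g|\le1}(|g|+|\Phi_g(x)-y|^{1/s})$. The function $\dis$ satisfies the triangle inequality up to a constant, and Lebesgue measure is doubling for its balls. If $\dis(x,y)\le1$, then
\begin{align}\label{Osc}
|x-y|\le C\dis(x,y)^{w_0},\qquad|v(x)-v(y)|\le C\max_{j\le q}\dis(x,y)^{w_j}\|X_jv\|_\infty .
\end{align}
\end{lemma}

\begin{proof}
The bounds \eqref{Osc} follow from the definition and $\|\nabla v\|_\infty\le C\max_{j\le q}\|X_jv\|_\infty$. Since $\dis(x,y)\le|x-y|^{1/s}\le C(1+\dis(x,y))$, the other claims need proof only at small scales $r$.

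Deleting from $g$ its components of weight greater than $s$ moves $\Phi_g(x)$ by $O(|g|^s)$. So, up to constants, $\dis(x,y)\le r$ means that $y=\Phi_g(x)+O(r^s)$ with $|g|\le Cr$. Symmetry now follows from $\Phi_g^{-1}=\Phi_{g^{-1}}$, and the triangle inequality follows from \eqref{BCH}.

For doubling, fix a small $\eta>0$. Cover $\{|g|\le Cr\}$ by boundedly many sets $\{g'h_i:|g'|\le\eta r\}$ with $|h_i|\le Cr$. If $\dis(x,y)<2r$, then \eqref{BCH} gives $\Phi_{h_i}^{-1}(y)=\Phi_{g'}(x)+O(r^s)$ for some $i$ and some $|g'|\le\eta r$. Cover the possible errors by boundedly many Euclidean balls of radius $(\eta r)^s$, with centres $v_l$. Then
$$
B_\dis(x,2r)\subset\bigcup_{i,l}\Phi_{h_i}\big(B_\dis(x,r)+v_l\big).
$$
The maps $\Phi_{h_i}$ have bounded Jacobians, so $|B_\dis(x,2r)|\le C|B_\dis(x,r)|$.
\end{proof}

From now on $\dis$ is replaced by its symmetrization. By \eqref{Osc}, $C^{\gamma/w_0}\subset C^\gamma_\dis$ for $\gamma<w_0$.

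A {\it test family} $(\psi_t)$ of weight $w$ is one of the following:
\begin{itemize}
\item $\psi_t=\phi_{t\omega}$ for $|t|\le\delta$, with $\omega\in\supp\Sigma$ and $w=1$;
\item $\psi_t=\e^{tX}$ for $|t|\le1$, with $X$ a bracket of weight $w\le s$;
\item $\psi_t(x)=x+tv$ for $|t|\le1$, with $|v|=1$ and $w=s$.
\end{itemize}
A {\it test operator} is an operator
$$
\cB u(x)=\int_{t>0}\big(u(\psi_t(x))+u(\psi_{-t}(x))-2u(x)\big)a(x,t)\,t^{-1-\frac\alpha w}\dif t,
$$
where $t$ runs over the range of the family and $\sup_t\|a(\cdot,t)\|_{C^{\beta/2}}\le1$. The operators $\cA_a$ and $|X_j|^{\alpha/w_j}$ are integrals of test operators against finite measures. So is $\Delta^{\alpha/(2s)}$, up to convolution with a finite measure. All bounds below are uniform over test operators.

\begin{lemma}\label{Step}
Let $0<r\le1$ and $|t|\le r^w$, and put $[v]_r:=\max_{j\le q}r^{w_j}\|X_jv\|_\infty$. Then $\dis(x,\psi_t(x))\le Cr$ and $[v\circ\psi_t]_r\le C[v]_r$. Moreover, for $1\le p\le\infty$,
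\begin{align}\label{Sec}
\|v\circ\psi_t+v\circ\psi_{-t}-2v\|_p\le Ct^2r^{-2w}\max_{I\ {\rm low},\,|I|\le2}r^{w(I)}\|X^Iv\|_p .
\end{align}
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{Geo} and \eqref{J}.

Call a vector field {\it $r$-bounded} if it equals $\sum_{j\le q}c_jr^{w_j}X_j$ with $c_j$ bounded in $C_b^\infty$ independently of $r$. By {\bf(UH)}, $r^sV$ is $r$-bounded for every $V\in C_b^\infty$. Hence so is $r^{w'}X$ for every bracket $X$ of weight $w'$, and so is the Lie bracket of two $r$-bounded fields.

Let $W_t:=(\p_t\psi_t)\circ\psi_t^{-1}$. The fields $r^wW_t$ and $r^{2w}\p_tW_t$ are $r$-bounded; for the first type of family this follows from \eqref{Z}. Since $\p_t^2(v\circ\psi_t)=((W_t^2+\p_tW_t)v)\circ\psi_t$, we get \eqref{Sec}.

Finally, put $v_\tau:=v\circ\psi_t\circ\psi_\tau^{-1}$. Then
$$
\p_\tau\big((X_jv_\tau)\circ\psi_\tau\big)=([W_\tau,X_j]v_\tau)\circ\psi_\tau .
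$$
Thus $[v_\tau]_r\le[v]_r+Cr^{-w}|\int_\tau^t[v_{\tau'}]_r\dif\tau'|$, and Gronwall's inequality bounds $[v_0]_r$.
\end{proof}

\subsection{A singular integral lemma}
We use the Cotlar--Stein lemma and the following theorem of Coifman and Weiss \cite{CW}; see also \cite[Chapters I and VII]{St}. On a doubling quasi-metric measure space, let $T$ be an $L^2$-bounded integral operator whose kernel satisfies
\begin{align}\label{Hor}
\sup_{y,y'}\int_{\dis(x,y)>C\dis(y,y')}|t(x,y)-t(x,y')|\dif x<\infty .
\end{align}
Then $T$ is bounded on $L^p$ for $1<p\le2$, with a norm controlled by these data.

\begin{lemma}\label{CZ}
Let $T_k$, $k\ge0$, have kernels $t_k$, and let $\eps>0$. Suppose that $T_k1=0$ and $\|T_k^*1\|_\infty\le C2^{-\eps k}$. Suppose also that both $t(x,y)=t_k(x,y)$ and $t(x,y)=t_k(y,x)$ satisfy
\begin{align}
\int|t(x,y)|(1+2^k\dis(x,y))^\eps\dif y&\le C,\label{CZ1}\\
\int|t(x,y)-t(x',y)|\dif y&\le C(2^k\dis(x,x'))^\eps.\label{CZ2}
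\end{align}
Then the finite sums $\sum T_k$ are uniformly bounded on $L^p$ for $1<p<\infty$, and on $C^\gamma_\dis$ for $0<\gamma<\eps/2$. Moreover, $\|T_kf\|_\infty\le C2^{-\gamma k}\|f\|_{(\gamma)}$.
\end{lemma}

\begin{proof}
Let $l\ge k$, $P\in\{T_k,T_k^*\}$ and $Q\in\{T_l,T_l^*\}$, and let $t$ be the kernel of $Q$. From
$$
QPf(x)=\int t(x,y)(Pf(y)-Pf(x))\dif y+Pf(x)\,Q1(x)
$$
we get $\|QP\|_{L^\infty\to L^\infty}\le C2^{-\eps(l-k)}$. Since $QP$ is bounded on $L^1$, its $L^2$ norm is at most $C2^{-\eps(l-k)/2}$. The Cotlar--Stein lemma gives the $L^2$ bound.

With $h=\dis(y,y')$, the integral \eqref{Hor} for $\sum T_k$ is at most $C\sum_k\min(2^kh,(2^kh)^{-1})^\eps\le C$. The same holds for the adjoint, and the $L^p$ bounds follow.

The bound for $\|T_kf\|_\infty$ follows from $T_k1=0$ and \eqref{CZ1}. Now let $h=\dis(x,x')\le2^{-k}$. H\"older's inequality between \eqref{CZ1} and \eqref{CZ2} gives
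\begin{align*}
|T_kf(x)-T_kf(x')|&\le C\|f\|_{(\gamma)}\int|t_k(x,y)-t_k(x',y)|\,\dis(x,y)^\gamma\dif y\\
&\le C\|f\|_{(\gamma)}2^{-\gamma k}(2^kh)^{\eps-\gamma}.
\end{align*}
Sum this over $2^kh\le1$ and use the sup bound for $2^kh>1$. The total is at most $Ch^\gamma\|f\|_{(\gamma)}$.
\end{proof}

\section{Regularity of the model resolvent}

In this section and the next, $\kappa=\kappa(z)$ does not depend on $x$. Put $\nu:=\kappa\nu_0$ and define a distribution on $G$ by
$$
L:=\sfb+\frac12\int_{\mR^n}\big(\delta_{J(z)}+\delta_{J(-z)}-2\delta_e\big)\nu(\dif z).
$$
By Hunt's theorem \cite{Hu}, $L$ generates a convolution semigroup $(\mu_t)$ of probability measures, with $\p_t\mu_t=L*\mu_t=\mu_t*L$. The probability measures
$$
U_\lambda:=\lambda\int_0^\infty\e^{-\lambda t}\mu_t\dif t
$$
commute with each other and satisfy $L*U_\lambda=\lambda(U_\lambda-\delta_e)$. By \eqref{J}, $\Theta_r$ maps the measure $U_\lambda$ built from $\kappa(r\,\cdot)$ to the measure $U_{\lambda r^{-\alpha}}$ built from $\kappa$. Our bounds are uniform in $\kappa$, so they can be rescaled.

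We have $\p_t^2\delta_{J(t\omega)}=\delta_{J(t\omega)}*(\xi*\xi+\p_t\xi)$. Hence, if $\|Y^I*F\|\le M\rho^{-w(I)}$ for $|I|\le2$, then
\begin{align}\label{LF}
\begin{split}
\|(\delta_{J(z)}+\delta_{J(-z)}-2\delta_e)*F\|&\le CM\big(1\wedge|z|^2\rho^{-2}\big),\\
\|L*F\|&\le CM\rho^{-\alpha}.
\end{split}
\end{align}
Fix $\chi_0\in C_c^\infty(\{|g|<1\})$ with $0\le\chi_0\le1$ and $\chi_0=1$ on $\{|g|\le\frac12\}$. The same computation shows that the generator maps $\chi_0\circ\Theta_{1/R}$ to a function bounded by $CR^{-\alpha}$. Therefore
\begin{align}\label{Tail}
\mu_t(|g|>R)\le CtR^{-\alpha},\qquad U_\lambda(|g|>R)\le C\lambda^{-1}R^{-\alpha}.
\end{align}

\begin{lemma}\label{Doe}
There are $c\in(0,\frac12]$ and a probability density $\varphi\in C_c^\infty(G)$, depending on $\kappa$ only through $\kappa_0$, such that $U_1\ge c\varphi$.
\end{lemma}

\begin{proof}
Let $\fh$ be the ideal generated by the copies of the $\sE_m$, and let $H=\exp\fh$. It has codimension one. Every $g\in G$ is uniquely $h\exp(\tau\sfb)$ with $h\in H$. The map $g\mapsto\tau$ is a homomorphism, and Haar measure is $\dif h\,\dif\tau$. Consider products
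$$
\Pi=g_0J(t_1\omega_1)g_1\cdots J(t_\ell\omega_\ell)g_\ell,\qquad t_i>0,\quad\omega_i\in\supp\Sigma .
$$
Call such a product {\it admissible} if $g_i=\exp(\tau_i\sfb)$ with $\tau_i>0$ for all $i$.

{\bf(1)} We claim that for some admissible product, the differential of $\Pi$ in $(t_1,\dots,t_\ell)$ has rank $\dim\fh$. We have
$$
(\p_{t_i}\Pi)\Pi^{-1}=\Ad_{\Pi_i}\xi(t_i,\omega_i)\in\fh,
$$
where $\Pi_i$ is the partial product ending with $J(t_i\omega_i)$. Let $\mathcal W$ be the span of these vectors over all admissible products.

Putting two more factors in front shows that $\mathcal W$ is invariant under $\Ad_{\exp(\tau\sfb)J(t\omega)}$ for $\tau,t>0$. By continuity and finite dimension, it is invariant under $\Ad_{\exp(\tau\sfb)}$, $\Ad_{J(t\omega)}$ and their inverses. Differentiating, it is invariant under brackets with $\sfb$ and with $\xi(t,\omega)$. It also contains $\xi(t,\omega)$. Since $\xi$ is a polynomial in $t$, the space $\mathcal W$ is an ideal containing all $\sfz_m(\omega)$. Hence $\mathcal W=\fh$.

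Now append an arbitrary admissible product to a given one $\Pi$. The new derivative vectors, over all choices, span $\Ad_\Pi\mathcal W=\fh$. So a rank less than $\dim\fh$ can always be increased, and the claim follows. Denote the resulting parameters by $g_i^*=\exp(\tau_i^*\sfb)$, $t_i^*$ and $\omega_i^*$.

{\bf(2)} By the inverse function theorem with parameters, there are neighbourhoods $\mathcal N_i$ of $g_i^*$ and $\mathcal N_i'$ of $\omega_i^*$, a nonempty open set $\mathcal O\subset H$ and $c>0$ with the following property. For all $g_i\in\mathcal N_i$ and $\omega_i\in\mathcal N_i'\cap\supp\Sigma$, the $H$-component of $\Pi$ maps Lebesgue measure on $\{|t_i-t_i^*|<t_i^*/2\text{ for all }i\}$ to a measure at least $c1_{\mathcal O}\dif h$.

Let $\mu^\eta_t$ be the semigroup obtained by removing the jumps with $|z|>\eta$. It is carried by $\{\tau=t\}$. On $C_c^\infty(G)$ its generator differs from that of the pure drift by $O(\eta^{2-\alpha})$. By Duhamel's formula, we can fix $\eta<\min_it_i^*/2$, depending on $\kappa$ only through $\kappa_0$, such that $\mu^\eta_{\tau_i}(\mathcal N_i)\ge\frac12$ for all $\tau_i$ in a fixed interval around $\tau_i^*$.

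Let $\bar\nu$ be the image of $1_{|z|>\eta}\nu$ under $J$. Keeping only the event that exactly $\ell$ jumps have $|z|>\eta$, we get
$$
U_1\ge\int_{(0,\infty)^{\ell+1}}\e^{-(1+\|\bar\nu\|)\sum\tau_i}\,\mu^\eta_{\tau_0}*\bar\nu*\mu^\eta_{\tau_1}*\dots*\bar\nu*\mu^\eta_{\tau_\ell}\,\dif\tau_0\cdots\dif\tau_\ell .
$$
We have $\nu\ge\kappa_0^{-1}\nu_0$ and $\Sigma(\mathcal N_i')>0$. So for $\tau_i$ in the intervals above, the integrand is at least $c1_{\mathcal O}\dif h$ on the coset $\{\tau=\sum\tau_i\}$. After integration, $U_1$ dominates a fixed multiple of Haar measure on a fixed open set.
\end{proof}

The next proposition is the key estimate. What matters is that $\theta$ is strictly larger than $\alpha$.

\begin{proposition}\label{Key}
There is $\theta>\alpha$ such that $\Gamma:=U_1*U_{2^\alpha}$ can be written as $\sum_{j\ge0}F_j$, where $F_j\in C_c^\infty(G)$ is supported in $\{|g|\le4^j\}$ and, for every word $I$,
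$$
\|Y^I*F_j\|\le C_I2^{j(w(I)-\theta)} .
$$
\end{proposition}

\begin{proof}
Put $\theta_*:=\alpha(1+w_0/N)<2\alpha$. For $1\le i\le D+1$, an {\it $i$-word} is a word whose letters are all at least $i$. Consider two statements.
\begin{enumerate}
\item[(P$_i$)] For every $\theta\in(0,\theta_*)$ and $\rho\in(0,1]$ there is a measure $\Gamma^\rho$ with $\|\Gamma-\Gamma^\rho\|\le C_\theta\rho^\theta$ and $\|Y^I*\Gamma^\rho\|\le C_{\theta,I}\rho^{-w(I)}$ for all $i$-words $I$.
\item[(Q$_i$)] For every $\theta\in(0,\theta_*)$ we can write $\Gamma=\sum_{j\ge0}m_j$ with $\|Y^I*m_j\|\le C_{\theta,I}2^{j(w(I)-\theta)}$ for all $i$-words $I$.
\end{enumerate}
The only $(D+1)$-word is the empty one, so (Q$_{D+1}$) holds with $m_0=\Gamma$. We show that (P$_i$) implies (Q$_i$), and that (Q$_{i+1}$) implies (P$_i$).

{\bf(1)} Assume (P$_i$). Put $m_0:=\Gamma^1$ and $m_j:=\Gamma^{2^{-j}}-\Gamma^{2^{1-j}}$ for $j\ge1$. Then $\|m_j\|\le C2^{-j\theta}$, and $\|Y^I*m_j\|\le C_I2^{jw(I)}$ for $i$-words. The Landau--Kolmogorov inequality on the line, applied to $t\mapsto\int f\,\dif(\delta_{\exp tY}*m)$, gives
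$$
\|Y*m\|\le C_K\|m\|^{1-\frac1K}\|Y^{*K}*m\|^{\frac1K},\qquad K\ge2 .
$$
Applying this one letter at a time, we obtain the bound of (Q$_i$) with $\theta(1-1/K)^{|I|}$ in place of $\theta$. Since $K$ is arbitrary, (Q$_i$) follows.

{\bf(2)} Assume (Q$_{i+1}$), and fix $\theta$, the measures $m_j$ and $\rho\in(0,1]$. Put $\lambda:=\rho^{-\alpha}$. Choose an integer $1\le\ell\le C\log(2/\rho)$ with $(1-c)^\ell\le\rho^{2\alpha}$, where $c$ comes from Lemma \ref{Doe}. The resolvent identity reads
$$
(\delta_e-U_\lambda)*U_{\lambda'}=\tfrac{\lambda'}{\lambda}\,U_\lambda*(\delta_e-U_{\lambda'}).
$$
So $\|(\delta_e-U_\lambda^{*\ell})*U_{\lambda'}\|\le2\ell\lambda'/\lambda$. Using this for $\lambda'=1$ and $\lambda'=2^\alpha$ gives
\begin{align}\label{Two}
\big\|\Gamma-2U_\lambda^{*\ell}*\Gamma+U_\lambda^{*2\ell}*\Gamma\big\|\le C\ell^2\rho^{2\alpha}.
\end{align}
It is therefore enough to approximate $U_\lambda^{*\ell}*\Gamma$; the term with $2\ell$ is treated in the same way.

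Write $\psi_\rho$ for the image of a measure $\psi$ under $\Theta_\rho$. By Lemma \ref{Doe} and scaling, $U_\lambda=c\varphi_\rho+(1-c)U'$ with a probability measure $U'\le2U_\lambda$. Expanding according to the first occurrence of $\varphi_\rho$, we get
\begin{align}\label{Split}
U_\lambda^{*\ell}=\int\delta_g*\varphi_\rho*\delta_{g'}\,Q(\dif g,\dif g')+(1-c)^\ell U'^{*\ell},
\end{align}
where $Q:=\sum_{k<\ell}c(1-c)^kU'^{*k}\otimes U_\lambda^{*(\ell-1-k)}$ has mass at most one. Repeated halving gives $|g_1\cdots g_\ell|\le\ell^C\max_k|g_k|$. Hence \eqref{Tail} yields
\begin{align}\label{QT}
Q(|g|\vee|g'|>R)\le C\ell^C(\rho/R)^\alpha .
\end{align}

{\bf(3)} Let $2^j\rho\le1$ and put
$$
R_j:=2^{-j}(2^j\rho)^{-w_0/N}\ge\rho .
$$
We claim that, for $|g|,|g'|\le R_j$ and every $i$-word $I$,
\begin{align}\label{Cl}
\rho^{w(I)}\|Y^I*\delta_g*\varphi_\rho*\delta_{g'}*m_j\|\le C_I2^{-j\theta}.
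\end{align}
Let $l\ge i$, let $\psi\in C_c^\infty(G)$ and let $m$ be a measure. We use \eqref{Ad} to move $Y_l$ across $\delta_g$, and let the leading term act on $\psi_\rho$. The other terms have strictly larger weight, and we move them across $\psi_\rho$ and $\delta_{g'}$. This gives
\begin{align*}
\rho^{w_l}Y_l*\delta_g*\psi_\rho*\delta_{g'}*m={}&\delta_g*(Y_l*\psi)_\rho*\delta_{g'}*m\\
&+\sum A\;\delta_g*(p_{l_1l_2}\psi)_\rho*\delta_{g'}*\big(2^{-jw_{l_3}}Y_{l_3}*m\big).
\end{align*}
The sum runs over $w_l<w_{l_1}\le w_{l_2}\le w_{l_3}$, and
$$
A=\rho^{w_l}\,p_{ll_1}(g)\,\rho^{w_{l_2}-w_{l_1}}\,p_{l_2l_3}(g')\,2^{jw_{l_3}} .
$$
In particular $l_3\ge i+1$. Since $w_l\ge w_0$ and $w_{l_3}-w_l\le N$,
$$
|A|\le C\rho^{w_l}R_j^{w_{l_3}-w_l}2^{jw_{l_3}}=C(2^j\rho)^{w_l-(w_{l_3}-w_l)w_0/N}\le C .
$$
All terms on the right have the same form as the measure we started from, so the identity can be iterated. It bounds the left side of \eqref{Cl} by $C_I\max2^{-jw(I')}\|Y^{I'}*m_j\|$, where $I'$ runs over the $(i+1)$-words with $|I'|\le|I|$. This proves \eqref{Cl}.

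Now set
$$
\Lambda:=\sum_{j:\,2^j\rho\le1}\ \int_{|g|,|g'|\le R_j}\delta_g*\varphi_\rho*\delta_{g'}*m_j\;Q(\dif g,\dif g').
$$
By \eqref{Cl}, $\|Y^I*\Lambda\|\le C_I\rho^{-w(I)}$ for all $i$-words. Note that $(\rho/R_j)^\alpha=(2^j\rho)^{\theta_*}$. So \eqref{Split} and \eqref{QT} give
$$
\|U_\lambda^{*\ell}*\Gamma-\Lambda\|\le\rho^{2\alpha}+C\sum_{2^j\rho>1}2^{-j\theta}+C\ell^C\sum_{2^j\rho\le1}2^{-j\theta}(2^j\rho)^{\theta_*}\le C\ell^C\rho^\theta .
$$
The logarithmic factor $\ell^C$ is absorbed by lowering $\theta$ by an arbitrarily small amount. Together with \eqref{Two}, this proves (P$_i$).

{\bf(4)} By induction, (P$_1$) holds. Replace $\Gamma^\rho$ by $(\chi_0\circ\Theta_{\rho^2})\Gamma^\rho$. By \eqref{Tail}, this changes it by at most $C\rho^{2\alpha}+C\rho^\theta$ in norm. The right invariant derivatives of the cutoff are bounded, so the bounds in (P$_1$) persist. Step {\bf(1)}, with exponents in $(\alpha,\theta_*)$, now produces the $F_j$. They are smooth because all their derivatives are finite measures.
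\end{proof}

Put $\lambda_k:=2^{k\alpha}$ and
$$
\Gamma_k:=\lambda_k^{-1}U_{\lambda_k}-\lambda_{k+1}^{-1}U_{\lambda_{k+1}}=(1-2^{-\alpha})\lambda_k^{-1}\,U_{\lambda_k}*U_{\lambda_{k+1}} .
$$
For given $k,j\ge0$ we abbreviate
$$
M:=2^{-k\alpha-j\theta},\qquad\rho:=2^{-k-j}.
$$
Rescaling Proposition \ref{Key} gives $\Gamma_k=\sum_jF_{kj}$, with $F_{kj}$ supported in $\{|g|\le2^{2j-k}\}$ and
\begin{align}\label{Fkj}
\begin{split}
\|Y^I*F_{kj}\|&\le C_IM\rho^{-w(I)},\\
\|Y^I*F_{kj}*Y_i\|&\le C_I2^{3jN}M\rho^{-w(I)-w_i}.
\end{split}
\end{align}
The second bound follows from the first, the support property and \eqref{Ad}.

\section{A parametrix for frozen intensity}

At $g=e$ we have $\tilde Y_j\Phi_g(x)=X_j(x)$. So we can fix $r_0\in(0,1)$ such that the vectors $\tilde Y_j\Phi_g(x)$, $j\le q$, span $\mR^d$ uniformly for $x\in\mR^d$ and $|g|\le r_0$. Put $\chi:=\chi_0\circ\Theta_{1/r_0}$ and
$$
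\pi(m)f(x):=\int_G\chi(g)f(\Phi_g(x))\,m(\dif g).
$$
Clearly $\|\pi(m)\|_\rS\le C\|m\|$. If $F$ is smooth, then $\pi(F)$ has a smooth kernel, because $g\mapsto\Phi_g(x)$ is a submersion. Write $\|F\|_{[\ell]}:=\max\{\|Y^I*F\|:I\text{ low},\ |I|\le\ell\}$.

\begin{lemma}\label{Tr}
For smooth $F$ we have $\|\nabla^\ell\pi(F)\|_\rS\le C_\ell\|\chi F\|_{W^{\ell,1}}$. If $F$ is supported in $\{|g|\le r\}$ with $r\le r_0/2$, then
\begin{align}
\|X_i\pi(F)-\pi(Y_i*F)\|_\rS&\le Cr^{N-w_i-s}\|F\|_{[1]},&&i\le D,\label{T1}\\
\|X_iX_j\pi(F)-\pi(Y_i*Y_j*F)\|_\rS&\le Cr^{N-3s}\|F\|_{[2]},&&i,j\le q.\label{T2}
\end{align}
Moreover, for $i\le q$,
\begin{align}\label{T3}
\|X_i\pi(F)^*\|_\rS\le C\Big(\|F\|+\|F*Y_i\|+r^{N-s}\max_{j\le q}\|F*Y_j\|\Big).
\end{align}
\end{lemma}

\begin{proof}
For an amplitude $A(x,g)$ supported in $\{|g|<r_0\}$, put $\Op(A)f(x):=\int A(x,g)f(\Phi_g(x))\dif g$. Then $\|\Op(A)\|_\rS\le C\int\sup_x|A(x,g)|\dif g$.

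Express the first error in \eqref{BCH1} through the spanning vectors $\tilde Y_j\Phi_g(x)$. This gives the exact identity
$$
X_i[f\circ\Phi_g](x)=\Big(\tilde Y_i+\sum_{j\le q}c_{ij}(x,g)\tilde Y_j\Big)[f(\Phi_g(x))],
$$
where $c_{ij}$ has order $N-w_i$. The fields $\tilde Y_j$ are divergence free, so integration by parts in $g$ yields
\begin{align}\label{Amp}
X_i\Op(A)=\Op\Big(X_iA-\tilde Y_iA-\sum_{j\le q}\tilde Y_j(c_{ij}A)\Big).
\end{align}
Iterating \eqref{Amp} with $A=\chi F$ and using {\bf(UH)} proves the first claim.

Take $A=F$. Then $X_iA=0$ and $-\tilde Y_iA=Y_i*F$. The remaining terms have coefficients of order $N-w_i-s$, which gives \eqref{T1}. For low indices this order is at least $N-2s$. A second application of \eqref{Amp} lowers it by at most $s$, which gives \eqref{T2}.

Finally, $\pi(F)^*=\Op(A)$ with $A(x,g)=F(g^{-1})\det\nabla\Phi_g(x)$. Inversion exchanges left and right derivatives, so \eqref{Amp} gives \eqref{T3}.
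\end{proof}

Below, $k\ge k_*$ for a large fixed $k_*$. For $j\le k/10$ we put
$$
S_{kj}:=\pi(F_{kj}),\qquad S_k:=\sum_{j\le k/10}S_{kj}.
$$

\begin{lemma}\label{Sk}
Let $j\le k/10$. For low words with $|I|\le2$ and for $i\le q$,
\begin{align}\label{S1}
\|X^IS_{kj}\|_\rS\le CM\rho^{-w(I)},\qquad\|X_iS_{kj}^*\|_\rS\le C2^{3jN}M\rho^{-w_i}.
\end{align}
Moreover,
\begin{align}\label{S2}
\|\cL S_{kj}-\pi(L*F_{kj})\|_\rS\le C2^{-k\alpha/5}.
\end{align}
\end{lemma}

\begin{proof}
Write $F=F_{kj}$ and $r:=2^{-4k/5}$. Then $F$ is supported in $\{|g|\le r\}$, and $2^{-11k/10}\le\rho\le r$. By \eqref{N}, both $r^{N-3s}\rho^{-2s}$ and $r^{N-\alpha-s}\rho^{-s}$ are at most one. So \eqref{S1} follows from \eqref{Fkj} and Lemma \ref{Tr}. Also, by \eqref{T1}, the drift contributes at most $CM$ to \eqref{S2}.

For the jumps, put $r':=2^{-4k/(2-\alpha)}\le\rho$ and consider three ranges.

{\bf(1)} The jumps with $|z|>r$ contribute at most $Cr^{-\alpha}M\le C2^{-k\alpha/5}$ to each of the two operators in \eqref{S2}.

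{\bf(2)} By \eqref{Sec}, \eqref{S1} and \eqref{LF}, the jumps with $|z|\le r'$ contribute at most $CM\rho^{-2}r'^{\,2-\alpha}\le CM$ to each of them.

{\bf(3)} Let $z=|z|\omega$ with $r'<|z|\le r$. For $0\le t\le|z|$, put $F^t:=\delta_{J(t\omega)^{-1}J(z)}*F$. It is supported in $\{|g|\le Cr\}$, and $\p_tF^t=-\xi(t,\omega)*F^t$. By \eqref{Ad} and \eqref{Fkj},
$$
\|F^t\|_{[1]}\le CM\rho^{-s}(r/\rho)^N .
$$
Differentiating $(\pi(F^t)f)\circ\phi_{t\omega}$ in $t$, we find
\begin{align*}
&(\pi(F)f)\circ\phi_z-\pi(\delta_{J(z)}*F)f\\
&\qquad=\int_0^{|z|}\big(Z(t,\omega)\pi(F^t)f-\pi(\xi(t,\omega)*F^t)f\big)\circ\phi_{t\omega}\,\dif t .
\end{align*}
Insert \eqref{Z} and apply \eqref{T1} to each $Z_m(\omega)$. For the remainder in \eqref{Z}, use $\|\nabla\pi(F^t)\|_\rS\le C\|F^t\|_{[1]}$. The operator on the right then has norm at most
$$
Cr^{N-s}M\rho^{-s}(r/\rho)^N=CM(r^2/\rho)^N(r\rho)^{-s}\le CM2^{k(2s-N/2)} .
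$$
This range of $z$ has $\nu$-mass at most $C2^{4\alpha k/(2-\alpha)}$. By \eqref{N}, it contributes at most $CM$.

Since $M\le2^{-k\alpha}$, the bound \eqref{S2} follows.
\end{proof}

\begin{proposition}\label{Err}
For $0<\lambda\le\lambda_k$, put $E_k:=(\lambda-\cL)S_k-\pi(\lambda\Gamma_k-L*\Gamma_k)$. There is $\eps>0$ such that, for both $T=E_k$ and $T=S_k$,
$$
\|T\|_\rS+\|T\|_{L^\infty\to C^\eps}\le C2^{-\eps k}.
$$
\end{proposition}

\begin{proof}
We have $E_k=\sum_jE_{kj}$, where
$$
E_{kj}=\begin{cases}\pi(L*F_{kj})-\cL S_{kj},&j\le k/10,\\ \pi(L*F_{kj}-\lambda F_{kj}),&j>k/10.\end{cases}
$$
In the second case, \eqref{LF} and \eqref{Fkj} give $\|E_{kj}\|_\rS\le C2^{-j(\theta-\alpha)}$. In the first case we have \eqref{S2}. So in both cases $\|E_{kj}\|_\rS\le C2^{-\eps'(k+j)}$ for some $\eps'>0$.

Next, $\cL$ maps $C_b^3$ to $C_b^1$. By \eqref{LF} and \eqref{Fkj}, the norms $\|\chi F_{kj}\|_{W^{3,1}}$ and $\|\chi(L*F_{kj})\|_{W^{1,1}}$ are at most $C2^{C(k+j)}$; for the latter, use the derivatives $L*F_{kj}*Y_i$. Lemma \ref{Tr} then gives $\|E_{kj}\|_{L^\infty\to C^1_b}\le C2^{C(k+j)}$.

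Now use $\|f\|_{C^\eps}\le C\|f\|_\infty^{1-\eps}\|f\|_{C_b^1}^\eps$ with $\eps$ small, and sum over $j$. The same argument applies to $S_k$.
\end{proof}

\begin{proposition}\label{Sing}
There is $\eps>0$ such that, for every test operator $\cB$, the operators $T_k=\cB S_k$ satisfy the hypotheses of Lemma \ref{CZ}.
\end{proposition}

\begin{proof}
Write $\cB=\sum_{l\ge0}\cB_l$, where $\cB_l$ is the part with $2^{-(l+1)w}<t\le2^{-lw}$. Then $\|\cB_l\|_\rS\le C2^{l\alpha}$. Fix $j\le k/10$ and $l$, and put
$$
T:=\cB_lS_{kj},\qquad m:=j+|l-k|,\qquad\eps_1:=w_0\beta/2 .
$$
Note that $2^{l\alpha}M\le2^{\alpha m}$.

{\bf(1)} By \eqref{S1} and \eqref{Sec} with $r=\rho$,
$$
\|T\|_\rS\le C2^{-j(\theta-\alpha)}\,2^{(l-k-j)\alpha}\big(1\wedge2^{-2w(l-k-j)}\big).
$$
Since $\theta>\alpha$ and $2w>\alpha$, this gives, for some $\eps_2>0$,
\begin{align}\label{Small}
\|T\|_\rS\le C2^{-\eps_2m}.
\end{align}
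By Lemmas \ref{Geo} and \ref{Step}, the kernel of $T$ is supported in $\{\dis(x,y)\le C2^{2m-k}\}$.

{\bf(2)} Let $\|f\|_\infty\le1$ and $h:=2^k\dis(x,x')\le1$. For $v=S_{kj}f$, \eqref{S1} gives $[v]_{2^{-l}}\le CM2^{sm}$. By Lemma \ref{Step}, the same bound holds for $v\circ\psi_{\pm t}$ when $t\le2^{-lw}$. Also $|a(x,t)-a(x',t)|\le Ch^{\eps_1}$. Hence \eqref{Osc} yields
$$
|Tf(x)-Tf(x')|\le C2^{Cm}h^{\eps_1}.
$$
The same inequality holds for $T^*f=S_{kj}^*\cB_l^*f$, by \eqref{Osc} and the second bound in \eqref{S1}. For $h>1$, both inequalities follow from \eqref{Small}.

{\bf(3)} The function $S_{kj}1$ is constant, so $T1=0$. Next,
$$
a(\psi_{\pm t}^{-1}(x),t)\det\nabla\psi_{\pm t}^{-1}(x)-a(x,t)=O(t^{\beta/2}).
$$
Thus $\|\cB_l^*1\|_\infty\le C2^{l\alpha-l\eps_1}$, and $\|T^*1\|_\infty\le C2^{Cm}2^{-k\eps_1}$.

Take weighted geometric means of the bounds in {\bf(2)} and {\bf(3)} with \eqref{Small}, putting almost all the weight on \eqref{Small}. Use the support property for \eqref{CZ1}. For small $\eps$, the operator $T$ then satisfies the hypotheses of Lemma \ref{CZ} with constant $C2^{-\eps_2m/2}$. This is summable over $j$ and $l$.
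\end{proof}

By Lemma \ref{CZ}, the series $\sum_k\cB S_kf$ converges uniformly for $f\in C^\gamma_\dis$. For $f\in C_c^\infty$ its terms are supported in a fixed compact set. By density and the uniform bounds, it therefore converges in $L^p$ for every $f\in L^p$.

\section{Proofs of the main results}

We return to $\kappa=\kappa(x,z)$. Fix $\eps<(\alpha\wedge\beta)/2$ for which Propositions \ref{Err} and \ref{Sing} hold, and put $\gamma_0:=w_0\eps/2$. We treat two cases together. Either $\mX=L^p$ with $1<p<\infty$, and then we set $\gamma=0$; or $\mX=C^\gamma_\dis$ with $0<\gamma<\gamma_0$, and then we set $p=\infty$.

\begin{proposition}\label{Inv}
There are arbitrarily large $\lambda$, depending on $\kappa$ only through $\kappa_0$ and $\beta$, with the following property. For each $f\in\mX$ there is a sequence $u_K$ in $W^{2,p}$ (in $C_b^2$ if $p=\infty$) such that $\|(\lambda-\cL)u_K-f\|_p\to0$ and, for every test operator $\cB$,
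$$
\|u_K\|_\mX+\|\cB u_K\|_\mX\le C\|f\|_\mX .
$$
If $p=\infty$, then also $\|u_K\|_{C^\eps}\le C\|f\|_\mX$.
\end{proposition}

\begin{proof}
{\bf(1)} Let $\eta\in(0,\delta)$. Take a smooth partition of unity $\zeta_i(x)=\zeta(x/\eta-i)$, $i\in\mathbb Z^d$, with $\zeta$ compactly supported, and put $x_i:=\eta i$. If the functions $f_i$ are supported in the Euclidean balls $B(x_i,R)$ with $R\ge\eta$, then
\begin{align}\label{Loc}
\begin{split}
\big\|(\|\zeta_if\|_\mX)_i\big\|_{\ell^p}&\le C\eta^{-\gamma/w_0}\|f\|_\mX,\\
\Big\|\sum_if_i\Big\|_\mX&\le C(R/\eta)^d\big\|(\|f_i\|_\mX)_i\big\|_{\ell^p}.
\end{split}
\end{align}
A superscript $i$ marks objects built from the frozen intensity $\kappa(x_i,\cdot)$. For a large $k_0$, put $\lambda:=\lambda_{k_0}$ and
$$
P_K^i:=\sum_{k=k_0}^KS_k^i,\qquad P_Kf:=\sum_iP_K^i(\zeta_if).
$$
The sum of the $\Gamma_k^i$ telescopes, and $L*U_\lambda=\lambda(U_\lambda-\delta_e)$. Hence
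\begin{align}\label{Tel}
(\lambda-\cL^i)P_K^i=\Big(1-\frac{\lambda}{\lambda_{K+1}}\Big)\pi(U^i_{\lambda_{K+1}})+\sum_{k=k_0}^KE_k^i .
\end{align}
All operators here enlarge supports by a bounded distance. If $k_0$ is large in terms of $\eta$, then $P_K^i(\zeta_if)$ is supported in $B(x_i,C\eta)$.

{\bf(2)} We have $\cL-\cL^i=\cA_{a_i}$ with $a_i(x,z):=\kappa(x,z)-\kappa(x_i,z)$. On functions supported in $B(x_i,C\eta)$, this operator equals $\cA_{a_i'}+\cA_{a_i''}$, where
$$
a_i':=\tilde\zeta_i\,a_i1_{|z|\le\eta},\qquad a_i'':=a_i1_{|z|>\eta}.
$$
Here $\tilde\zeta_i$ is a cutoff at scale $\eta$, equal to one on a large enough multiple of that ball.

By {\bf(H2)}, $\|a_i'(\cdot,z)\|_{C^{\beta/2}}\le C\eta^{\beta/2}$. So Proposition \ref{Sing} and Lemma \ref{CZ} show that $\cA_{a_i'}P_K^i$ has norm at most $C\eta^{\beta/2}$ on $\mX$. Its values are supported in $B(x_i,C\eta)$.

The operator $\cA_{a_i''}$ is bounded on $L^p$ and on $C^\eps\subset C^\gamma_\dis$, with norm at most $C_\eta$. By Proposition \ref{Err}, both $\cA_{a_i''}P_K^i$ and $\sum_kE_k^i$ have norm at most $C_\eta2^{-\eps k_0}$ on $\mX$.

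From \eqref{Tel} and \eqref{Loc} we conclude that
\begin{align}\label{Par}
(\lambda-\cL)P_Kf=\Big(1-\frac{\lambda}{\lambda_{K+1}}\Big)\sum_i\pi(U^i_{\lambda_{K+1}})(\zeta_if)+\cR_Kf,
\end{align}
where
$$
\|\cR_K\|_{\mX\to\mX}\le C\eta^{\beta/2-\gamma/w_0}+C_\eta2^{-\eps k_0}.
$$
Choose first $\eta$ and then $k_0$ so that this is at most $\frac12$.

{\bf(3)} Let $K\to\infty$. By \eqref{Tail}, the first term on the right of \eqref{Par} tends to $f$ in the norm $\|\cdot\|_p$. By Proposition \ref{Err} and the last paragraph of Section 4, $\cR_Kf$ converges in $\|\cdot\|_p$ to a limit $\cR f$, and $\|\cR\|_{\mX\to\mX}\le\frac12$. To sum over $i$ in these limits, use \eqref{Loc} and dominated convergence if $p<\infty$. If $p=\infty$, the rates of convergence are uniform in $i$.

Put $u_K:=P_K(I+\cR)^{-1}f$. Then $(\lambda-\cL)u_K\to f$. The regularity of $u_K$ follows from Lemma \ref{Tr}. The bounds follow from \eqref{Loc}, Lemma \ref{CZ} and Propositions \ref{Err} and \ref{Sing}.
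\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
It is enough to consider real functions.

{\bf(1)} Suppose first that, for some finite $C'$,
\begin{align}\label{Inj}
\|v\|_p\le C'\|(\lambda-\cL)v\|_p,\qquad v\in W^{2,p}.
\end{align}
Given $u\in W^{2,p}$, apply Proposition \ref{Inv} to $f=(\lambda-\cL)u$. By \eqref{Inj}, $u_K\to u$ in $L^p$.

Let $\cB$ be a test operator, and let $\cB^\eta$ be its part with $t>\eta$. This is again a test operator, and it is bounded on $L^p$. Hence $\|\cB^\eta u\|_p\le C\|f\|_p$. Letting $\eta\to0$, we obtain
\begin{align}\label{Apr}
\|u\|_p+\|\cB u\|_p\le C\|(\lambda-\cL)u\|_p,
\end{align}
where $C$ does not depend on $C'$.

{\bf(2)} We now prove \eqref{Inj}. If $\kappa\equiv1$, the convexity of $|\cdot|^p$ and a change of variables give
\begin{align*}
p\int|v|^{p-2}v\,\cL v\le\int|v|^p\Big(&-{\rm div}\,b\\
&+\frac12\int_{|z|\le\delta}\big(\det\nabla\phi_z^{-1}+\det\nabla\phi_{-z}^{-1}-2\big)\nu_0(\dif z)\Big).
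\end{align*}
The integrand in $z$ is $O(|z|^2)$, so the right side is at most $C\|v\|_p^p$. Thus \eqref{Inj} holds when $\lambda$ is large.

In general, let $\cL_\tau$ have intensity $1-\tau+\tau\kappa$, for $0\le\tau\le1$. Proposition \ref{Inv} applies to all these operators with the same $\lambda$ and $C$. If \eqref{Inj} holds for $\cL_\tau$, then \eqref{Apr} gives
$$
\|(\cL_{\tau'}-\cL_\tau)v\|_p=|\tau'-\tau|\,\|\cA_{\kappa-1}v\|_p\le C_1|\tau'-\tau|\,\|(\lambda-\cL_\tau)v\|_p,
$$
with $C_1$ independent of $\tau$. So \eqref{Inj} holds for $\cL_{\tau'}$ whenever $|\tau'-\tau|\le1/(2C_1)$. After finitely many steps we reach $\tau=1$.

{\bf(3)} Integrating \eqref{Apr} over test operators bounds the last three terms in \eqref{Max}. The first is bounded through $b\cdot\nabla u=\cL u-\cA_\kappa u$. In the same way $\|u\|_{\mD_p}\le C\|(\lambda-\cL)u\|_p$.

The reverse inequality follows from \eqref{Max} for the intensity $1$, with $a$ a multiple of $\kappa$. By Proposition \ref{Inv}, the range of $\lambda-\cL$ is dense. So $\lambda-\cL$ extends to an isomorphism of $\mD_p$ onto $L^p$.
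\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
The maximum principle gives $\lambda\|v\|_\infty\le\|(\lambda-\cL)v\|_\infty$ for $v\in C_b^2$. Let $u\in C_b^3$. Then $f:=(\lambda-\cL)u$ belongs to $C^\beta\subset C^\gamma_\dis$, and the sequence of Proposition \ref{Inv} converges uniformly to $u$. H\"older norms are lower semicontinuous under pointwise convergence. Arguing with $\cB^\eta$ as above, we get
\begin{align}\label{Sch}
\|u\|_{C^\eps}+\|\cB u\|_{(\gamma)}\le C\big(\|\cL u\|_{(\gamma)}+\|u\|_{(\gamma)}\big).
\end{align}
Since $\gamma/w_0<\eps$, for every $\eta>0$ we have
\begin{align}\label{Int}
\|u\|_{(\gamma)}\le C\|u\|_{C^{\gamma/w_0}}\le\eta\|u\|_{C^\eps}+C_\eta\|u\|_\infty .
\end{align}
So $\|u\|_{(\gamma)}$ can be replaced by $\|u\|_\infty$ in \eqref{Sch}. Convolution with a finite measure is bounded on $C^\eps$, so the stated estimate follows as before.

Now let $\sigma(x,z)=\sigma(x)z$. Then
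$$
\|u\circ\phi_z\|_{C^{\gamma/w_0}}\le C(1+|z|)^{\gamma/w_0}\|u\|_{C^{\gamma/w_0}},\qquad\gamma/w_0<\alpha\wedge\beta .
$$
Hence the jumps with $|z|>\delta$ form a bounded operator on $C^{\gamma/w_0}$. By \eqref{Int}, their contribution is absorbed in the left side of \eqref{Sch}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co1}]
Regard $\cL-\p_t$ as an operator on $\mR^{1+d}$ with drift $b\cdot\nabla-\p_t$. All brackets other than the drift itself are unchanged. The drift has weight $\alpha\le s$ and supplies the time direction, so {\bf(UH)} holds on $\mR^{1+d}$. Now apply \eqref{Apr}, using translations in the $x$ directions as the test families for $\Delta_x^{\alpha/(2s)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co2}]
Take $\chi_1\in C_c^\infty(U')$ equal to one near $\overline U$, and $\chi_2\in C_c^\infty(\mR^d)$ equal to one near $\overline{U'}$. For $(z,z')\in\mR^n\times\mR^d$, put
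$$
\tilde b:=\chi_2b,\qquad\tilde\sigma(x,z,z'):=\chi_2(x)\sigma(x)z+(1-\chi_1(x))z'.
$$
Let the spectral measure be the sum of the surface measures on $\mathbb S^{n-1}\times\{0\}$ and $\{0\}\times\mathbb S^{d-1}$, and let $\kappa\equiv1$.

On $\overline{U'}$ the new brackets span all the old ones of the same weight. Outside $U'$ the new fields of weight one span $\mR^d$. By compactness, {\bf(UH)} holds with the same $s$, and Theorem \ref{Th1} applies to the new operator $\tilde\cL$.

Let $\delta$ be small and $u\in C_c^\infty(U)$. Then $\tilde\cL u$ is supported in $U'$, and the jumps in $z'$ do not contribute to it. On $U'$ it differs from $\cL^{(\alpha)}_{\sigma,b}u$ only by the jumps with $|z|>\delta$. These are bounded by $C\|u\|_\infty$, which proves the estimate.

If $\sigma$ is constant, the large jumps are bounded on $L^p$. If $p>sd/\alpha$, Sobolev's embedding gives $\|u\|_\infty\le\eta\|\Delta^{\alpha/(2s)}u\|_p+C_\eta\|u\|_p$, and the first term is absorbed.
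\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} Alexandre R.: Fractional order kinetic equations and hypoellipticity. Anal. Appl. 10 (2012), 237--247.

\bibitem{AMY} Androulidakis I., Mohsen O. and Yuncken R.: A pseudodifferential calculus for maximally hypoelliptic operators and the Helffer--Nourrigat conjecture. arXiv:2201.12060.

\bibitem{AN} Auscher P. and Niebel L.: Kinetic Sobolev spaces. arXiv:2603.17491.

\bibitem{BR} Bally V. and Rey C.: Approximation of Markov semigroups in total variation distance. Electron. J. Probab. 21 (2016).

\bibitem{Bo} Bouchut F.: Hypoelliptic regularity in kinetic equations. J. Math. Pures Appl. 81 (2002), 1135--1159.

\bibitem{CZ} Chen Z.-Q. and Zhang X.: $L^p$-maximal hypoelliptic regularity of nonlocal kinetic Fokker--Planck operators. J. Math. Pures Appl. 116 (2018), 52--87.

\bibitem{CNSW} Christ M., Nagel A., Stein E. M. and Wainger S.: Singular and maximal Radon transforms: analysis and geometry. Ann. of Math. 150 (1999), 489--577.

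\bibitem{CW} Coifman R. R. and Weiss G.: Analyse harmonique non-commutative sur certains espaces homog\`enes. Lecture Notes in Math. 242, Springer, 1971.

\bibitem{Fo} Folland G. B.: Subelliptic estimates and function spaces on nilpotent Lie groups. Ark. Mat. 13 (1975), 161--207.

\bibitem{G1} G\l owacki P.: The Rockland condition for nondifferential convolution operators. Duke Math. J. 58 (1989), 371--395.

\bibitem{G2} G\l owacki P.: Lipschitz continuity of densities of stable semigroups of measures. Colloq. Math. 66 (1993), 29--47.

\bibitem{HPZ} Hao Z., Peng X. and Zhang X.: H\"ormander's hypoelliptic theorem for nonlocal operators. arXiv:1901.06621.

\bibitem{HWZ} Hao Z., Wu M. and Zhang X.: Schauder estimates for nonlocal kinetic equations and applications. J. Math. Pures Appl. 140 (2020), 139--184.

\bibitem{Ho} H\"ormander L.: Hypoelliptic second order differential equations. Acta Math. 119 (1967), 147--171.

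\bibitem{HMP} Huang L., Menozzi S. and Priola E.: $L^p$ estimates for degenerate non-local Kolmogorov operators. J. Math. Pures Appl. 121 (2019), 162--215.

\bibitem{Hu} Hunt G. A.: Semi-groups of measures on Lie groups. Trans. Amer. Math. Soc. 81 (1956), 264--293.

\bibitem{IS} Imbert C. and Silvestre L.: The Schauder estimate for kinetic integral equations. Anal. PDE 14 (2021), 171--204.

\bibitem{Ma} Marino L.: Schauder estimates for degenerate stable Kolmogorov equations. arXiv:1910.03653.

\bibitem{MX} Morimoto Y. and Xu C.-J.: Hypoellipticity for a class of kinetic equations. J. Math. Kyoto Univ. 47 (2007), 129--152.

\bibitem{NSW} Nagel A., Stein E. M. and Wainger S.: Balls and metrics defined by vector fields I: Basic properties. Acta Math. 155 (1985), 103--147.

\bibitem{RS} Rothschild L. P. and Stein E. M.: Hypoelliptic differential operators and nilpotent groups. Acta Math. 137 (1976), 247--320.

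\bibitem{Ry} Ryu J.: Sobolev regularity for nondivergence form nonlocal equations with irregular kernels. arXiv:2611.20875.

\bibitem{St} Stein E. M.: Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals. Princeton University Press, 1993.

\bibitem{SJ} Sussmann H. J. and Jurdjevic V.: Controllability of nonlinear systems. J. Differential Equations 12 (1972), 95--116.

\bibitem{Zh1} Zhang X.: Nonlocal H\"ormander's hypoellipticity theorem. arXiv:1306.5016.

\bibitem{Zh2} Zhang X.: Fundamental solutions of nonlocal H\"ormander's operators. arXiv:1404.1731.

\end{thebibliography}

\end{document}
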